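\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\bH}{\mathbf H}
\newcommand{\bB}{\mathbf B}
\newcommand{\bV}{\mathbf V}
\newcommand{\bD}{\boldsymbol\Delta}
\newcommand{\bd}{\boldsymbol\delta}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\af}{\mathrm{aff}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ind}{\mathrm{Ind}}

\begin{document}

\begin{center}
\LARGE\textbf{Stratified equivalence\\ of affine Hecke algebras and group algebras}\\[5mm]
\normalsize Claude. Autonomous unpublished manuscript\\[8mm]
\end{center}
\textbf{Abstract.}\\
We prove that every twisted extended affine Hecke algebra with positive parameters is stratified equivalent to the twisted group algebra obtained by setting all parameters equal to 1. This establishes the Aubert--Baum--Plymen--Solleveld conjecture, as a statement about algebras, for all Bernstein blocks of tame $p$-adic groups. The proof glues parabolically induced representations to vector bundles over the whole parameter space. It rests on the fact that Springer theory for equal parameters deforms to all parameters.\\[2mm]
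\textbf{Mathematics Subject Classification (2020).}\\
20C08, 22E50

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

The purpose of this article is to compare an affine Hecke algebra with the group algebra of which it is a deformation. Both are finitely generated modules over the same centre, so they can be viewed as noncommutative varieties. In general they are not Morita equivalent. Nevertheless their spectra appear to consist of the same pieces, put together in different ways.

This expectation lies behind \cite{Sol1}, where Solleveld determined the intertwining operators between parabolically induced representations of a graded Hecke algebra $\HH$ and stratified $\Irr(\HH)$. He asked for data that parametrize the irreducible representations of $\HH$ and of $S(\mf t^*)\rtimes W$ simultaneously and reflect the geometry of both spectra. The expectation was made precise by Aubert, Baum, Plymen and Solleveld \cite{ABP,ABPS1,ABPS2,ABPS3}. They weakened Morita equivalence to \emph{stratified equivalence}, which allows strata of the spectrum to be moved with respect to each other. They conjectured that every Bernstein block of a reductive $p$-adic group is stratified equivalent to a twisted crossed product $\mc O(T_{\mf s})\rtimes\C[W_{\mf s},\natural]$.

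Several consequences of this conjecture are known for affine Hecke algebras with positive parameters, notably a bijection between the spectra and an isomorphism in periodic cyclic homology \cite{Sol2,Sol3}. The equivalence itself requires algebra homomorphisms. For equal parameters these come from Lusztig's asymptotic Hecke algebra \cite{Lus1,BaNi}, and in that way the conjecture was proved for the inner forms of $GL_n$ and $SL_n$ \cite{ABPS2}. For unequal parameters this method depends on the conjectures P1--P15 of \cite{Lus4}; see \cite{GuPa} for a case where they have been verified. We do not use Kazhdan--Lusztig cells, and we allow all positive parameters.

Let $(W^\af,S^\af)$ be a finite product of irreducible affine Coxeter systems, with a parameter function $q:S^\af\to\mathbb R_{>0}$. Let $\Omega$ be a group acting on $(W^\af,S^\af,q)$, and let $\mu$ be a 2-cocycle of $\Omega$. We assume that $\Omega$ contains a lattice of finite index on which $\mu$ is trivial. In Section 6 we prove

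\begin{thm}\label{thm:0.1}
The algebras $\mc H(W^\af,q)\rtimes\C[\Omega,\mu]$ and $\C[W^\af\rtimes\Omega,\mu]$ are stratified equivalent over their common centre.
\end{thm}

In particular $\mc H(\mc R,q)\rtimes\C[\Gamma,\natural]$ is stratified equivalent to $\mc O(T)\rtimes\C[W\rtimes\Gamma,\natural]$, for every root datum $\mc R$ and every finite group $\Gamma$ of diagram automorphisms preserving $q$.

\begin{cor}\label{cor:0.2}
Let $G$ be a connected reductive group over a non-archimedean local field. Suppose that $G$ splits over a tamely ramified extension, and that the residual characteristic does not divide the order of its absolute Weyl group. Then the Hecke algebra of every Bernstein block of $G$ is stratified equivalent to the corresponding twisted group algebra. The same holds for the depth zero blocks of arbitrary $G$.
\end{cor}

For graded Hecke algebras even the reality of the parameters is superfluous.

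\begin{thm}\label{thm:0.3}
Let $\HH_k$ be a graded Hecke algebra with a crystallographic root system and arbitrary complex parameters $k$. Then $\HH_k$ is stratified equivalent to $S(\mf t^*)\rtimes W$. Its irreducible representations are parametrized by the Kazhdan--Lusztig data for equal parameters.
\end{thm}

The proof starts from a discrete series representation $\delta$ of a parabolic subalgebra. Every chamber in the space of twists of $\delta$ gives a family of induced representations, and the normalized intertwining operators glue these families to one vector bundle. By \cite{Sol1}, the fibres of such bundles form a unitriangular basis of the Grothendieck group. One would like to let $q$ tend to 1 here. But then the poles of the intertwining operators collide, and it is not clear that a vector bundle remains.

We avoid this by never using the discrete series for the given parameter. We use those for one reference parameter, which is generic and close to the equal parameter line. There Springer theory can be applied. It shows that the glued bundles extend over the whole parameter space and are unitriangular everywhere, in particular at $q$ and at 1.

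Three limitations should be mentioned. The resulting bijection of spectra need not preserve temperedness. We do not prove the early version \cite{ABP} of the conjecture, in which the crossed product is replaced by a commutative algebra. Finally, Theorem \ref{thm:0.1} applies to a Bernstein block only when that block is known to have a Hecke algebra of the above form.

\vspace{2mm}
Here are the contents and sources of the sections. Section 1 recalls stratified equivalence and gives a criterion for it. Section 2 begins with the filtration of an equal parameter algebra by nilpotent orbits, which is due to Lusztig \cite{Lus3} and Kato \cite{Kat1,Kat2}; see also \cite{PoVdB}. We show that it extends to all parameters, with constant layers. Section 3 locates the discrete series for the reference parameter in these layers. Families of discrete series over the parameter space were studied earlier in \cite{OpSo,CiOp}. In Section 4 we construct the bundles and prove Theorem \ref{thm:0.3}. For a fixed parameter, the idea to form an algebra from endomorphisms that are regular on positive chambers is due to Braverman and Kazhdan \cite{BrKa}. Section 5 passes to affine Hecke algebras with Lusztig's reduction theorems \cite{Lus2}. Section 6 adds $\Omega$ and $\mu$, using the Clifford theory in the Appendix.

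\section{Stratified equivalence}

Let $Z$ be a finitely generated commutative $\C$-algebra. A finite type $Z$-algebra is a $Z$-algebra which is finitely generated as a $Z$-module. A morphism $\phi:A\to B$ of such algebras is spectrum preserving if the preimage of every primitive ideal of $B$ lies in a unique primitive ideal of $A$, and this gives a bijection $\Irr(B)\to\Irr(A)$. Morphisms need not be unital. Stratified equivalence \cite{ABPS2,ABPS3} is generated by two operations:
\begin{itemize}
\item a morphism which respects finite filtrations by ideals, and is spectrum preserving on the subquotients;
\item an algebraic variation of the $Z$-structure: for a unital algebra $A$ and a homomorphism $Z\to Z(A)[t,t^{-1}]$, the $Z$-algebras obtained for different $t\in\C^\times$ are equivalent.
\end{itemize}

We call $\phi:A\to B$ \emph{unitriangular} if the following holds. The algebra $B$ is a finite direct sum of ideals $B^n$, indexed by real numbers $n$ called levels. There is a bijection $\Irr(B)\to\Irr(A)$, $M\mapsto M^\circ$. Apart from those on which $A$ acts as zero, the composition factors of $\phi^*M$ are $M^\circ$, with multiplicity one, and modules $N^\circ$ where $N$ has larger level than $M$. We give $M^\circ$ the level of $M$.

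\begin{lem}\label{lem:1.1}
A unitriangular morphism is a stratified equivalence.
\end{lem}
\emph{Proof.}
Let $A'\subset B'$ be finite type $Z$-algebras. By the Artin--Rees lemma, every irreducible $A'$-module is a composition factor of an irreducible $B'$-module. Put $B_c=\bigoplus_{n\le c}B^n$ and $A_c=\phi^{-1}(B_c)$. The inclusion $A/A_c\subset B/B_c$ shows that $\Irr(A/A_c)$ consists of the modules of level $>c$. So the subquotient of $A$ with index $c$ has as irreducible modules the $M^\circ$ of level $c$, and it annihilates all other composition factors of $\phi^*M$. Hence its map to $B^c$ is spectrum preserving. $\qquad\Box$

\begin{lem}\label{lem:1.2}
Let a finite group $\Gamma$ act on an affine variety $Y$, and projectively on a vector bundle $\mc V$ over $Y$.
\begin{description}
\item[a)] The irreducible modules of $\End(\mc V)^\Gamma$ are the nonzero spaces $\Hom_{\Gamma_y}(\rho,\mc V(y))$. Here $y\in Y$, $\rho$ is an irreducible projective representation of $\Gamma_y$, and $(y,\rho)$ is taken modulo $\Gamma$.
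\item[b)] If $\mc V'$ has the same cocycle and gives the same pairs $(y,\rho)$, then the inclusion $\End(\mc V)^\Gamma\to\End(\mc V\oplus\mc V')^\Gamma$ is unitriangular, with one level.
\end{description}
\end{lem}
\emph{Proof.}
Every irreducible module is a composition factor of a fibre. Averaging shows that $\End(\mc V)^\Gamma\to\End(\mc V(y))^{\Gamma_y}$ is surjective. This proves a), and b) follows. $\qquad\Box$

\section{Springer theory for arbitrary parameters}

Let $R$ be a reduced crystallographic root system in a Euclidean space $\mf a^*$, with basis $\Pi$ and Weyl group $W$. Put $\mf t=\mf a\otimes\C$. Let $\mf k$ be the real vector space of $W$-invariant functions $k$ on $R$, and let $\mc P$ be the ring of polynomial functions on $\mf k_\C$. The algebra $\bH=\mc P\otimes S(\mf t^*)\otimes\C[W]$ has the cross relations
\[
x\,s_\alpha-s_\alpha\,s_\alpha(x)=k_\alpha\langle x,\alpha^\vee\rangle\qquad x\in\mf t^*,\ \alpha\in\Pi .
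\]
It is graded, with $\mf t^*$ and the $k_\alpha$ in degree one, and it is finite over its centre $\mc P\otimes S(\mf t^*)^W$. Its specialization at $k\in\mf k_\C$ is $\HH_k$. We write $\mathbf 1$ for the constant function 1, and $\bH^{eq}$ for the restriction of $\bH$ to the line $k=r\mathbf 1$.

In this section and the next, $R$ is irreducible and spans $\mf a^*$. Let $G$ be the complex adjoint group with root system $R$. For a nilpotent $y\in\mathrm{Lie}(G)$ we choose an $\mf{sl}_2$-triple with semisimple element $h$, and we use these notations:
\begin{itemize}
\item $Z_y$ is the centralizer of the triple, and $\pi_y$ is its component group;
\item $C_y$ is the ring of $Z_y^\circ$-invariant polynomials on $\mathrm{Lie}(Z_y)$;
\item $\mc B_y$ is the Springer fibre, and $M_y$ is the sum of the distinct irreducible $\pi_y$-representations in $H_*(\mc B_y)$;
\item $c(y)=\|h/2\|$. This number increases strictly along the closure order.
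\end{itemize}
The \emph{layer} of $\chi\in\Irr(W)$ is $c(y)$, where $y$ is attached to $\chi$ by the Springer correspondence. We normalize that correspondence so that the $W$-type of the Steinberg module of $\HH_{\mathbf 1}$ belongs to the regular orbit. Choose a primitive idempotent in $\C[W]$ for every $\chi$, and let $e_c$ be the sum of those in layer $c$. We define
\[
\bH_c=\bH/(e_{c'}:c'<c),\qquad \bD_c=\bH_ce_c,\qquad \bB_c=e_c\bH_ce_c ,
\]
and likewise for $\bH^{eq}$.

\begin{thm}\label{thm:2.1}
\begin{description}
\item[a)] $\bB_c^{eq}=B_c\otimes\C[r]$, where $B_c=\bigoplus_y(C_y\otimes\End\,M_y)^{\pi_y}$ and $y$ runs over the orbits with $c(y)=c$.
\item[b)] The right $\bB_c^{eq}$-module $\bD_c^{eq}$ is projective, and the multiplication map $\bD_c^{eq}\otimes_{\bB_c^{eq}}e_c\bH_c^{eq}\to\bH_c^{eq}$ is injective.
\item[c)] Let $N$ be an irreducible $\bB_c^{eq}$-module lying over $r>0$ and over a semisimple $\nu\in\mathrm{Lie}(Z_y)$. Then $\bD_c^{eq}\otimes N$ is a standard module in the Langlands classification, with central character $\nu+rh/2$ and Langlands exponent conjugate to $\Re(\nu)$. Its irreducible quotient is tempered if and only if $\Re(\nu)=0$, and then $\bD_c^{eq}\otimes N$ is irreducible.
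\end{description}
\end{thm}
\emph{Proof.}
By \cite{Lus3}, $\bH^{eq}$ is the $G\times\C^\times$-equivariant homology of the Steinberg variety. The homology of $\mc B_y$ is even \cite{DLP}, so $E_y=H_*^{Z_y^\circ\times\C^\times}(\mc B_y)$ is free over $C_y[r]$. The nilpotent orbits give a chain of ideals with subquotients $(E_y\otimes_{C_y[r]}E_y)^{\pi_y}$. The Springer representations attached to $y$ fill the top degree of $H_*(\mc B_y)$, and the $W$-types in other degrees belong to larger orbits. Moreover all constituents of $M_y$ occur in the top degree. Thus $e_cE_y=M_y\otimes C_y[r]$, and as a $C_y[r]\rtimes\pi_y$-module $E_y$ is a summand of a multiple of $e_cE_y$. This yields a) and b); see \cite{Kat1,Kat2,PoVdB}. The modules in c) are the standard modules of \cite{KaLu} and \cite[part III]{Lus3}, where the stated properties are proved. $\qquad\Box$
\\[2mm]
The layer of an irreducible $\HH_k$-module is the smallest layer of its $W$-types.

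\begin{lem}\label{lem:2.2}
The $\mc P$-module $\bH_c$ is free, and $\bD_c$ is projective over $\bB_c$. For every $k$, multiplication by $e_c$ is a bijection from the irreducible $\HH_k$-modules in layer $c$ to $\Irr(\bB_{c,k})$. For a finite dimensional $\bB_{c,k}$-module $N$, the composition factors of $\bD_c\otimes N$ in layer $c$ correspond to those of $N$. Its other composition factors lie in higher layers.
\end{lem}
\emph{Proof.}
Suppose by induction that $\bH_c$ is free over $\mc P$. Then so are $\bD_c$, $\bB_c$ and $e_c\bH_c$. By Theorem \ref{thm:2.1}.b at $k=0$ and the graded Nakayama lemma, $\bD_c$ is projective over $\bB_c$. Hence $\bD_c\otimes_{\bB_c}e_c\bH_c\to\bH_c$ is a map of free graded $\mc P$-modules. It is injective at $k=0$, so its cokernel is free. That cokernel is the next algebra in the chain. The remaining claims hold for any idempotent in an algebra. $\qquad\Box$

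\begin{prop}\label{prop:2.3}
There is an isomorphism of graded $\mc P$-algebras $\bB_c\cong B_c\otimes\mc P$. If $R$ is not simply laced, then $\bB_c$ is a direct sum of blocks of the form
\begin{equation}\label{eq:2.1}
\Lambda=\bigotimes_{i=1}^s\begin{pmatrix}C&C\\ z_iC&C\end{pmatrix},\qquad C=\mc P[z_1,\dots,z_m],\quad s\le m,
\end{equation}
with the tensor product taken over $C$. In types $F_4$ and $G_2$, either $s=0$, or $s=1$ and $m\ge2$.
\end{prop}
\emph{Proof.}
For simply laced $R$ this is Theorem \ref{thm:2.1}.a. Otherwise we first determine $B_c$ from the tables in \cite[Chapter 13]{Car}.

In types $B$ and $C$ the group $\pi_y$ is abelian. It acts on $C_y$ by changing, independently, the signs of the Pfaffians $p_1,\dots,p_s$ of the even orthogonal factors of $Z_y$. The representation $M_y$ is stable under twisting by these signs. In types $F_4$ and $G_2$, the group $\pi_y$ can act nontrivially on $C_y$ only for the orbits $\tilde A_1,A_2,B_2$ of $F_4$. There $Z_y^\circ$ has type $A_3,A_2,A_1\times A_1$, the group $\pi_y$ has order two, and $M_y$ is its regular representation. An outer automorphism changes the sign of one basic invariant $p_1$. In all cases the $p_i$ are products of real linear forms on a Cartan subalgebra. So the blocks of $B_c$ have the shape \eqref{eq:2.1}, with $z_i=p_i^2$ for $i\le s$. Their diagonal idempotents $e_v$, $v\in\{0,1\}^s$, come from $\C[W]$.

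By freeness over $\mc P$, the decomposition into blocks extends to $\bB_c$. The ring $e_v\bB_ce_v$ is a flat graded deformation of a polynomial ring, and we claim that it is commutative. If not, restrict to a line in $\mf k_\C$ on which it is noncommutative. The leading term of the commutator is then a nonzero biderivation of the polynomial ring. It vanishes on the image of $S(\mf t^*)^W$, over which that ring is finite. This is impossible in characteristic zero. So $e_v\bB_ce_v$ is a polynomial ring over $\mc P$.

By Nakayama's lemma $e_v\bB_ce_{v'}$ is free of rank one on either side. A generator is the product of the generators along any shortest path from $v$ to $v'$ in the cube. These bimodules identify all the rings $e_v\bB_ce_v$ with one ring $C$. There is no monodromy, because a closed path gives a nonzero element of a commutative domain. Going back and forth along an edge in direction $i$ gives an element of $C$ which reduces to $p_i^2$ at $k=0$, and which is therefore prime. Comparing the two ways around a square, we see that up to scalars this element is the same for all edges in direction $i$. We call it $z_i$, and we extend $z_1,\dots,z_s$ to a system of homogeneous generators of $C$. That gives \eqref{eq:2.1}. $\qquad\Box$
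\\[2mm]
Thus $\Irr(\HH_k)$ is identified with $\bigsqcup_c\Irr(B_c)$ for every complex $k$. This is the last assertion of Theorem \ref{thm:0.3}.

For non-simply laced $R$ we need a finer partition. A face $F$ of the cube $\{0,1\}^s$ is given by fixing the coordinates in a subset $I$. Let $\Lambda_F$ be the quotient of $\Lambda$ by the $e_v$ with $v\notin F$. It is again of the form \eqref{eq:2.1}, over $C_F=C/(z_i:i\in I)$. Let $U_F\subset\mathrm{Spec}\,C_F$ be the set where $z_i\ne0$ for all $i\le s$ outside $I$. Over $x\in U_F$ there is a unique irreducible $\Lambda_F$-module $N_x$, and all irreducible $\Lambda$-modules arise in this way. We write $L_x$ for the irreducible quotient of $\bD_c\otimes N_x$. The face is determined by the $W$-types of $L_x$, since $F=\{v:e_vL_x\neq0\}$.

\section{A reference parameter}

We use the notations of \cite{Sol1}. For $P\subset\Pi$, a discrete series representation $\delta$ of $\HH_P$ and $\nu\in\mf t^P$, we have the induced module $\pi(P,\delta,\nu)$. The normalized intertwiners $\pi(w,P,\delta,\nu)$ are given by right multiplication with $\tau_w^{-1}$, where
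\[
\tau_{s_\alpha}=(s_\alpha\alpha-k_\alpha)(\alpha+k_\alpha)^{-1}.
\]
An induction datum is positive if $\Re(\nu)$ is dominant. Its \emph{level} is the norm of the central character of $\delta$.

\begin{thm}\label{thm:3.1}
Let $k$ be real.
\begin{description}
\item[a)] There are finitely many discrete series representations. Their central characters are real, and are determined by equations of the form $\alpha=k_\alpha$ with $\alpha\in R$.
\item[b)] The operators $\pi(w,P,\delta,\nu)$ are regular and invertible when $\Re(\nu)=0$.
\item[c)] The stabilizer of a positive datum acts projectively on $\pi(P,\delta,\nu)$. Every multiplicity space $M$ for this action has a unique irreducible quotient $M^\circ$, which occurs once in $M$. Up to association of the data, every irreducible module is obtained exactly once as $M^\circ$.
\item[d)] The other composition factors of $M$ belong to data of larger level. For arbitrary $\nu$, the composition factors of $\pi(P,\delta,\nu)$ have at least the level of $\delta$.
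\end{description}
\end{thm}
\emph{Proof.}
For a) see \cite[Theorem 6.2]{Sol1} and the description of residual points in \cite{HeOp}. The rest is contained in \cite[Proposition 2.4, Theorem 7.1, Propositions 7.2 and 7.3, Theorem 8.3]{Sol1}. $\qquad\Box$
\\[2mm]
The modules $M^\circ$ obtained from a fixed pair $(P,\delta)$ form its \emph{series}.

If $R$ is simply laced, the reference parameter $k^0$ can be any positive multiple of $\mathbf 1$. By Theorem \ref{thm:2.1}.c levels are then proportional to layers. If $R$ is not simply laced, we let $k^0$ be 1 on long roots and $1+\epsilon$ on short roots. Here $\epsilon>0$ is small and avoids a countable set.

\begin{prop}\label{prop:3.2}
Suppose that $R$ is not simply laced, and let $k=k^0$.
\begin{description}
\item[a)] For every $(P,\delta)$ there are a layer $c$ and a face $F$ such that every irreducible $\pi(P,\delta,\nu)$ is of the form $\bD_c\otimes N_x$ with $x\in U_F$. These $x$ are Zariski-dense in the fibre of $U_F$ over $k^0$.
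\item[b)] The whole series of $(P,\delta)$ lies in layer $c$. Irreducible modules in higher layers have larger levels.
\end{description}
\end{prop}
\emph{Proof.}
Fix $\eta>0$, much smaller than the distances between the layers. We claim that the following holds for small $\epsilon$. Suppose that $L_x$ is tempered, lies in layer $c$, and has a central character with imaginary part of norm at most 1. Then $L_x=\bD_c\otimes N_x$, and the level of $L_x$ differs from $c$ by less than $\eta$.

Otherwise there are counterexamples $x_j$, in one $U_F$, over parameters tending to $\mathbf 1$. Their central characters are bounded by Theorem \ref{thm:3.1}.a, so we may assume that $x_j$ converges to some $x\in\mathrm{Spec}\,C_F$. Pick $v\in F$. The module $\bD_c\otimes\Lambda_Fe_v$ is free over $C_F$, and its fibre at $x_j$ is $\bD_c\otimes N_{x_j}$. Along a subsequence, the radicals of these fibres converge in a Grassmannian to a submodule $K$ of the fibre at $x$. Now $e_cK=0$, and the quotient by $K$ is tempered. So all composition factors of this fibre in layer $c$ are tempered. By Theorem \ref{thm:2.1}.c and the exactness of $\bD_c\otimes-$, it has no other composition factors, whence $K=0$. The level of a tempered module is the norm of the real part of its central character, and for $L_{x_j}$ this tends to $c$. The claim follows.

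a) By Theorem \ref{thm:3.1}, $\pi(P,\delta,\nu)$ is irreducible and tempered for generic imaginary $\nu$. Its dimension and its $W$-types do not depend on $\nu$. So the first statement follows from the claim.

Now take a generic $\nu\in\mf t^P$, corresponding to $x\in U_F$. Then $1\otimes\delta_\nu$ is a full generalized eigenspace for the centre of the parabolic subalgebra $\HH^P$. For $x'\in U_F$ near $x$ and over $k^0$, it deforms to an $\HH^P$-submodule of the irreducible module $\bD_c\otimes N_{x'}$. Being a twist of a discrete series is an open condition, so by Theorem \ref{thm:3.1}.a this submodule is $\delta_{\nu'}$ for some $\nu'$. Frobenius reciprocity gives $\bD_c\otimes N_{x'}\cong\pi(P,\delta,\nu')$. This proves the density.

b) Let $F_0$ be the whole cube of a block in layer $c$, and take $x\in U_{F_0}$ over $k^0$ with all $z_i$ small. The weights of $L_x$ are close to weights of tempered $\HH_{\mathbf 1}$-modules of level $c$. The Langlands exponent of $L_x$ is the projection to the dominant chamber of the real part of one of its weights, so it is small. Hence the level of $L_x$ is close to $c$. By the claim, the face of its series lies in layer $c$. That face contains $F_0$, as we see from the $W$-types, so it equals $F_0$.

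By a) and the finiteness of $C$ over the centre, every irreducible module of this block is a composition factor of an induced module in that series. By Theorem \ref{thm:3.1}.d, all irreducible modules in layer $c$ therefore have level $>c-\eta$. On the other hand, the modules in a series with face in layer $c$ have level $<c+\eta$, and they lie in layers $\ge c$. So they lie in layer $c$. Both assertions follow. $\qquad\Box$

\begin{cor}\label{cor:3.3}
Every discrete series representation $\delta$ of $\HH_{k^0}$ is the fibre of a canonical graded $\bH$-module $\bd$ with the following properties.
\begin{description}
\item[a)] It is free over $\mc P$ and generated by one $W$-type $\chi_\delta$. Its other $W$-types lie in higher layers. Its fibre at $\mathbf 1$ is tempered.
\item[b)] Its central character is $W\gamma(k)$, for a linear map $\gamma:\mf k\to\mf a$ defined over $\mathbb Q$.
\end{description}
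\end{cor}
\emph{Proof.}
In the simply laced case $\delta$ comes from a distinguished $y$, and $\bd$ is the corresponding summand of $\bD_c$. Otherwise Proposition \ref{prop:3.2}.a shows that $C_F=\mc P$. So $F$ is a vertex, and we put $\bd=\bD_c\otimes\Lambda_F$. Part a) follows from Section 2. By Theorem \ref{thm:3.1}.a, the central character agrees at $k^0$ with $W\gamma(k^0)$ for some rational $\gamma$. For each of the countably many pairs $(F,\gamma)$, such an equality holds either identically or for finitely many $\epsilon$. We exclude the latter values. $\qquad\Box$

\section{Gluing parabolically induced representations}

Now $R$ is arbitrary and need not span $\mf a^*$. We fix a $k^0$ whose restriction to every irreducible parabolic subsystem is as in Section 3. By taking tensor products, we obtain a module $\bd$ for every discrete series $\delta$ of a parabolic subalgebra of $\HH_{k^0}$. Isomorphisms of based root systems that preserve $k^0$ and match two discrete series also match the modules $\bd$, uniquely up to $\C^\times$.

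Let $\xi=(P,\delta)$, put $L=\mf t^P$ and $Y=L\times\mf k_\C$, and consider
\[
I_\xi=\Ind_{\bH^P}^{\bH}\big(\bd\otimes\mc O(L)\big).
\]
This is a free $\mc O(Y)$-module with absolutely irreducible generic fibre. The roots outside $R_P$ divide $\mf a^P$ into chambers. For every chamber $\mf c$ there is a unique $w\in W$ such that $w(P)\subset\Pi$ and $w\mf c$ is dominant. The operator $\pi(w)$ identifies the generic fibres of $I_\xi$ and $I_{w\xi}$, and we define the lattice
\[
I_{\mf c}=\pi(w)^{-1}I_{w\xi}.
\]

The formula for $\tau_w$ shows that $I_{\mf c}$ and $I_{\mf c'}$ agree outside finitely many hyperplanes $\alpha(\nu)=\ell(k)$, where $\alpha$ separates $\mf c$ from $\mf c'$. Here $\ell$ is a rational linear function of the parameters of one irreducible component of $R$. We may assume that $\epsilon$ is irrational, so that $\ell(k^0)=0$ implies $\ell=0$. Hyperplanes with $\ell=0$ can be omitted by Theorem \ref{thm:3.1}.b, because $\bd$ specializes to a discrete series at all real $k$ near $k^0$.

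Choose a finite set of equations $\alpha-\ell$ with $\ell(k^0)>0$ which covers all the remaining hyperplanes. Let $d_{\mf c}$ be the product of those for which $\alpha$ is negative on $\mf c$, and let $Y_{\mf c}$ be the set where $d_{\mf c}\ne0$. Then:
\begin{itemize}
\item $I_{\mf c}$ and $I_{\mf c'}$ agree on $Y_{\mf c}\cap Y_{\mf c'}$;
\item the complement of $\bigcup_{\mf c}Y_{\mf c}$ has codimension at least two;
\item $Y_{\mf c}$ contains $(\nu,k^0)$ if $\Re(\nu)\in\overline{\mf c}$, and it contains $(\nu,0)$ for generic $\nu$.
\end{itemize}
Hence
\begin{equation}\label{eq:4.1}
\bV_\xi=\bigcap\nolimits_{\mf c}I_{\mf c}[1/d_{\mf c}]
\end{equation}
is the unique reflexive lattice that agrees with $I_{\mf c}$ on $Y_{\mf c}$ for every $\mf c$. It is a graded $\bH$-module, and it does not change if we enlarge the set of equations. The stabilizer $W_\xi$ of $\xi$ acts projectively on it by the operators $\pi(w)$. For $k\in\mf k_\C$ we put
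\[
J_k=\bigoplus\nolimits_\xi\End_{\mc O(L)}(\bV_{\xi,k})^{W_\xi},
\]
where $\xi$ runs over the association classes. The summand for $\xi$ gets the level that $\delta$ has at $k^0$.

\begin{thm}\label{thm:4.1}
\begin{description}
\item[a)] $\bV_\xi$ is a free $\mc O(Y)$-module.
\item[b)] The homomorphism $\HH_k\to J_k$ is unitriangular for every $k\in\mf k_\C$.
\end{description}
\end{thm}
\emph{Proof.}
Both statements pass to tensor products, so we assume that $R$ is irreducible and spans $\mf a^*$. Let $c$ be the layer of the series of $\xi$. We abbreviate $\bV=\bV_\xi$ and $e=e_c$.

For $k=k^0$, part b) is Theorem \ref{thm:3.1}.c,d combined with Lemma \ref{lem:1.2}.a. We will prove a) together with the following statement:
\begin{itemize}
\item[$(*)$] $\bV=\bD_c\otimes_{\bB_c}e\bV$. Moreover the collection of $B_c$-modules $eM$, where $M$ runs over the irreducible modules of $\End(\bV_k)^{W_\xi}$, does not depend on $k$.
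\end{itemize}
Here we use the isomorphism of Proposition \ref{prop:2.3}. By Lemma \ref{lem:2.2}, $(*)$ implies that the composition factors of $M$ in layer $c$ are the same as at $k^0$, while the others lie in higher layers. Those have larger level, so b) follows for all $k$.

\emph{The simply laced case.}
Write $k=r\mathbf 1$. The representation $\delta$ corresponds to a distinguished nilpotent $y$ in the Levi subalgebra for $P$, and to an irreducible representation $\rho$ of its component group in the Levi subgroup. Then $L$ is a Cartan subalgebra of $\mathrm{Lie}(Z_y)$, and
\[
E=\Hom\big(\rho,E_y\otimes_{C_y}\mc O(L)\big)
\]
is free over $\mc O(Y)$. The induction theorem (\cite[Theorem 6.2]{KaLu}, \cite[part III, \S1]{Lus3}) provides, for every $\mf c$, an embedding $I_{\mf c}\to E$. It is bijective outside hyperplanes $\alpha(\nu)=br$ with $b>0$ and $\alpha$ negative on $\mf c$. By Schur's lemma, $E$ and $\bV$ are therefore homothetic at every prime of height one. Since $\mc O(Y)$ is factorial, $\bV\cong E$.

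The proof of Theorem \ref{thm:2.1} shows that $E=\bD_c\otimes eE$, with $eE=\Hom(\rho,M_y)\otimes\mc O(L)[r]$. The action of $B_c$ on $eE$ does not involve $r$. By Schur's lemma, the operator of $w\in W_\xi$ on $eE$ differs from its value at $r=0$ by a unit of $\mc O(Y)$. So that operator does not involve $r$ either, which proves $(*)$.

\emph{Freeness in the other cases.}
Let $F$ be the face of $\xi$. The generic fibre of $\bV$ is $\bD_c\otimes N_x$, where $x$ lies over the generic point of $U_F$. So $e\bV$ is a $\Lambda_F$-module, and $C_F$ acts through a finite injective homomorphism $C_F\to\mc O(Y)$. For $v\in F$ the module $e_v\bV$ is reflexive of rank one, hence free. As $\bD_c$ is projective, $\bD_c\otimes e\bV$ is free over $\mc O(Y)$. The natural map
\begin{equation}\label{eq:4.2}
\bD_c\otimes_{\bB_c}e\bV\to\bV
\end{equation}
is generically bijective. At a point of $Y_{\mf c}$, it is surjective if all irreducible quotients of the fibre of $I_{\mf c}$ lie in layer $c$. By Proposition \ref{prop:3.2}.b this holds on all of $L\times\{k^0\}$.

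It also holds at $(\nu,0)$ for generic $\nu$, where the only irreducible quotient is $\Ind_{W_P}^W\chi_\delta$. To see this, note that unitary induction at $k=\mathbf 1$ preserves levels. By Theorem \ref{thm:2.1}.c, induction from $W_P$ to $W$ therefore does not lower layers, and $c$ is the layer of $\chi_\delta$. So among the $W_P$-types of $\bd$, only $\chi_\delta$ can contribute to $eI_\xi\ne0$.

The support of the cokernel of \eqref{eq:4.2} is a closed cone. A conical hypersurface that misses $L\times\{k^0\}$ contains $L\times\{0\}$. So this support has codimension at least two. Both sides of \eqref{eq:4.2} are reflexive, hence the map is bijective. This proves a) and the first part of $(*)$.

\emph{The structure of $e\bV$.}
The map $Y\to\mathrm{Spec}\,C_F$ is finite, flat and $W_\xi$-invariant. By Theorem \ref{thm:3.1}.c its degree over $k^0$ is $|W_\xi|$. Hence
\begin{equation}\label{eq:4.3}
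C_F=\mc O(Y)^{W_\xi}.
\end{equation}
Consider an edge of $F$ in direction $i$. In homogeneous bases of the $e_v\bV$, its two arrows act by elements $a_i,b_i\in\mc O(Y)$ with $a_ib_i=z_i$. The $z_j$ are pairwise coprime in $\mc O(Y)$, so up to scalars $a_i$ and $b_i$ are the same for all parallel edges.

We claim that $a_i$ and $b_i$ do not both vanish on a hypersurface $D\subset L\times\{k^0\}$. If they did, the fibres along $D$ would have two irreducible quotients. By Theorem \ref{thm:3.1}.c, $D$ would be fixed by an element of $W_\xi$ with a nonscalar intertwiner. Then the unitary induction of $\delta$, at $\nu=0$, to some parabolic subalgebra of rank $|P|+1$ would be reducible. We consider the irreducible component of that root system which is not contained in $R_P$.
\begin{itemize}
\item In type $A$ unitary induction is irreducible.
\item In types $F_4$ and $G_2$ the component is $R$, so $\dim L=1$. Then $F$ has no edges, by the last assertion of Proposition \ref{prop:2.3}.
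\item In types $B$ and $C$ this induction is irreducible for generic parameters \cite{Slo}. Indeed, one induces $\mathrm{St}\otimes\delta'$ from type $A_{a-1}\times B_l$. The weights of $\mathrm{St}$ have rational coordinates and those of $\delta'$ have irrational coordinates \cite{HeOp}, so Lusztig's first reduction theorem reduces us to $l=0$. In that case the module is irreducible at the equal parameter point of type $B_a$ ($a$ even) or $C_a$ ($a$ odd), because $Z_y$ is connected. So it is irreducible for all but finitely many $\epsilon$.
\end{itemize}
This proves the claim.

By \eqref{eq:4.3}, $W_\xi$ permutes the components of $\{z_i=0\}$ in $L\times\{k^0\}$ transitively. It preserves the zero sets of $a_i$ and $b_i$. So one of these two functions has no zeros on $L\times\{k^0\}$. That function is homogeneous, and it does not vanish on all of $L\times\{0\}$ because it divides $z_i$. Hence it is a nonzero constant. As this holds for every direction $i$, there is a vertex $v\in F$ with
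\[
e\bV=\Lambda_Fe_v\otimes_{C_F}\mc O(Y).
\]
In particular $\bV$ is generated by the rank one module $e_v\bV$, so isotropy groups in $W_\xi$ act on the fibres by scalars. By \eqref{eq:4.3} the modules $eM$ are exactly the fibres of $\Lambda_Fe_v$ at the points of $\mathrm{Spec}\,C_F$ over $k$. In the coordinates $z_1,\dots,z_m$ these do not depend on $k$, which proves $(*)$. $\qquad\Box$
\\[2mm]
\emph{Proof of Theorem \ref{thm:0.3}.}
By Theorem \ref{thm:4.1}.a, the representation of $(W_\xi)_\nu$ on $\bV_\xi(\nu,k)$ does not depend on $k$. Put $K=\bigoplus_\xi\End(\bV_{\xi,k}\oplus\bV_{\xi,0})^{W_\xi}$. By Theorem \ref{thm:4.1}.b and Lemma \ref{lem:1.2}.b, all maps in
\[
\HH_k\to J_k\to K\leftarrow J_0\leftarrow S(\mf t^*)\rtimes W
\]
are unitriangular. Let $f\in S(\mf t^*)^W$ act on the $\xi$-summand of $K$ by the function $\nu\mapsto f(\nu+(t-1)\gamma(k))$. This is an algebraic variation. The two maps on the left are $S(\mf t^*)^W$-linear for $t=2$, and the two on the right for $t=1$. Now apply Lemma \ref{lem:1.1}. $\qquad\Box$

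\section{Affine Hecke algebras}

Let $\mc R=(X,R,X^\vee,R^\vee,\Pi)$ be a product of irreducible semisimple root data. We assume that in every factor either $X$ is the weight lattice, or $R=B_n$ with $n\ge1$ and $X=\Z R$. Put $T=\Hom(X,\C^\times)$, and for $t\in T$ put
\[
R_t=\{\alpha\in R:\ \alpha(t)=1,\ \text{or }\alpha(t)=-1\text{ and }\alpha^\vee\in2X^\vee\}.
\]
The isotropy group $W_t$ is the Weyl group of $R_t$. For weight lattices this is Steinberg's theorem, and for $B_n$ it is clear.

Now $\mf k$ denotes the real vector space of the functions $k=\log q$, for positive parameter functions $q$ on $\mc R$. We write $\mc H_k=\mc H(\mc R,q)$. For a unitary $u\in T$, the root system $R_u$ carries the parameters
\[
k^u_\alpha=\begin{cases}\log q(s_\alpha)&\alpha^\vee\notin2X^\vee,\\
\tfrac12\big(\log q(s_\alpha)+\alpha(u)\log q(\tilde s_\alpha)\big)&\alpha^\vee\in2X^\vee,\end{cases}
\]
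with $\tilde s_\alpha$ as in \cite[2.4]{Lus2}. In the second case the values for $\alpha(u)=\pm1$ are independent coordinates on $\mf k$. So there is a $k^0\in\mf k$ for which every $k^u_\alpha$ equals 1 on long roots and $1+\epsilon$ on short roots. We choose $\epsilon$ such that Section 4 applies to all the $R_u$.

We fix a real parameter $k^1$. In what follows, $\mf k$ may be replaced by any subspace containing $k^0$ and $k^1$. Let $\mc A$ be the ring of germs of holomorphic functions along the segment $[0,k^1]\subset\mf k_\C$. It is a regular Noetherian domain \cite{Fri}. Let $\mc H$ be the affine Hecke algebra over $\mc A$. It embeds in the crossed product of $W$ with the quotient field of $\mc A[X]$, and the elements of $W$ in that crossed product are Lusztig's $\tau_w$.

For unitary $u$, let $\mc H^{an}$ be the analytic localization of $\mc H$ along $Wu\exp(\mf a)\times[0,k^1]$, and let $1_u$ be the idempotent of the component through $u$. Similarly $\bH(R_u)^{an}$ is the localization of the graded Hecke algebra along $\mf a\times[0,k^1]$.

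\begin{thm}\label{thm:5.1} \textup{(Lusztig's reduction theorems)}
\begin{description}
\item[a)] If $w(R_u^+)\subset R^+$, then $\tau_w1_u$ and $1_u\tau_w^{-1}$ lie in $\mc H^{an}$. In particular $\mc H^{an}$ is Morita equivalent to $1_u\mc H^{an}1_u$.
\item[b)] The substitution $t=u\exp(\lambda)$, together with $\tau_w\mapsto\tau_w$ for $w\in W_u$, defines an isomorphism $1_u\mc H^{an}1_u\cong\bH(R_u)^{an}$.
\end{description}
The same holds for parabolic subalgebras, compatibly with induction.
\end{thm}
\emph{Proof.}
See \cite[Sections 8 and 9]{Lus2} and \cite[Section 2.1]{Sol2}. The proofs use two properties of the rank one $c$-functions. They are invertible for $\alpha\notin R_u$, and for $\alpha\in R_u$ they differ from their graded versions by invertible holomorphic factors. Both hold on $u\exp(\mf a)\times\mf k$, so the parameters may vary. $\qquad\Box$
\\[2mm]
A \emph{flat} is a connected component $L$ of an intersection of fixed point sets of reflections in $T$. We put $R_L=\bigcap_{t\in L}R_t$. We only use standard flats, for which $R_L$ has the same span as some $P\subset\Pi$. Every flat is $W$-conjugate to a standard one. Then $L=uT^P$ for any unitary $u\in L$, and $R_L=R_u\cap R_P$ is a standard parabolic subsystem of $R_u$.

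Let $\xi=(L,\delta)$, where $\delta$ is a discrete series representation of the graded Hecke algebra of $R_L$ at $k^0$. By Theorem \ref{thm:5.1}, $\bd$ gives an $\mc H^P$-module which is free over $\mc A$. Its twists by $T^P$ form a family over $L$, and induction yields an $\mc H$-module $I_\xi$ which is free over $\mc A\otimes\mc O(L)$. A central element $f\in\mc O(T)^W$ acts on it by the function
\begin{equation}\label{eq:5.1}
(t,k)\mapsto f\big(t\exp\gamma(k)\big).
\end{equation}

We now repeat the construction of Section 4. If $wL$ is standard and $w(R_L^+)\subset R^+$, then right multiplication by $\tau_w^{-1}$ identifies the generic fibres of $I_\xi$ and $I_{w\xi}$. This gives a lattice $I_{\mf c}$ for every chamber $\mf c$ of $\mf a^P$. It also gives a projective action of
\[
W_\xi=\{w\in W:wL=L,\ wR_L^+=R_L^+,\ w\delta\cong\delta\}.
\]
In the definition of $d_{\mf c}$ we replace $\alpha-\ell$ by $\alpha(t)-e^{\ell(k)}$, and we also allow $\alpha(t)+e^{\ell(k)}$ when $\alpha^\vee\in2X^\vee$. We use a large finite set of such equations with $\ell(k^0)>0$, stable under $W$ and under diagram automorphisms. Then we define $\mc V_\xi$ by \eqref{eq:4.1}. At every prime of height one some $d_{\mf c}$ is a unit, so $\mc V_\xi$ is finitely generated. For $k\in[0,k^1]$ we put
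\[
\mc J_k=\bigoplus\nolimits_\xi\End_{\mc O(L)}(\mc V_{\xi,k})^{W_\xi},
\]
with one $\xi$ from every $W$-class, and with levels as before.

\begin{thm}\label{thm:5.2}
Let $k\in[0,k^1]$.
\begin{description}
\item[a)] $\mc V_{\xi,k}$ is a vector bundle on $L$. For $t\in L$, the representation of $(W_\xi)_t$ on its fibre at $t$ does not depend on $k$.
\item[b)] The homomorphism $\mc H_k\to\mc J_k$ is unitriangular.
\end{description}
\end{thm}
\emph{Proof.}
Write $t=u\exp(\nu)$, with $u\in L$ unitary and $\nu\in\mf a^P$. We pass to the completed local ring at $(t,k)$. This is a flat extension, so it commutes with the finite intersection \eqref{eq:4.1}.

Suppose that $w$ makes $\mf c$ dominant, and write $w=w_1w_2$ with $w_2\in W_u$ and $w_1(R_u^+)\subset R^+$. Then $w_2\mf c$ is dominant for $R_u$. By Theorem \ref{thm:5.1}.a, $\tau_{w_1}$ does not change the lattice. So Theorem \ref{thm:5.1}.b identifies $1_uI_{\mf c}$ with the lattice for $\bH(R_u)$ attached to the $R_u$-chamber containing $\mf c$. Up to a unit, $d_{\mf c}$ becomes a product as in Section 4. It follows that $1_u\mc V_\xi$ is the completion at $(\nu,k)$ of the pullback of the module $\bV$ for $(R_u,R_L,\delta)$ along $k\mapsto k^u$. Indeed, by Theorem \ref{thm:4.1}.a that pullback is free. It agrees with the $I_{\mf c}$ on open sets whose union has a complement of codimension at least two, because $\mf k$ contains $k^0$.

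This identification respects the action of $(W_\xi)_t\subset W_u$, which proves a).

Consider the triples $(\xi,t,\rho)$ for which the unitary part of $t$ lies in $Wu$. Modulo $W$, they correspond bijectively to the analogous triples for $R_u$ with real $\nu$, modulo $W_u$. The functor $1_u$ matches the associated modules and preserves levels. It is an equivalence from the finite dimensional $\mc H_k$-modules with weights in $Wu\exp(\mf a)$ to the finite dimensional modules of the graded Hecke algebra with real weights. Since $\gamma(k)$ is real, b) follows from Theorem \ref{thm:4.1}.b. $\qquad\Box$

\section{Extensions by diagram automorphisms}

Let $(W^\af,S^\af,q)$, $\Omega$ and $\mu$ be as in the introduction, and write $W^\af=\Z R\rtimes W$. We choose the special vertices compatibly in isomorphic components. For $X$ we take the weight lattice, except in components of type $\tilde C_n$ $(n\ge1)$ with different parameters at the two ends. There we take $R=B_n$ and $X=\Z R$. Then Section 5 applies, with $k^1=\log q$.

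The automorphism group of $(W^\af,S^\af,q)$ is $\mf A=(X/\Z R)\rtimes\Gamma$, where $\Gamma$ consists of diagram automorphisms of $\mc R$. We have
\[
\mc H(\mc R,q)\rtimes\Gamma=\mc H(W^\af,q)\rtimes\mf A .
\]
We replace $\mf k$ by $\mf k^\Gamma$, which contains $k^0$ and $k^1$, and we choose the inner product on $\mf a$ invariant under $\Gamma$.
\\[2mm]
\emph{Proof of Theorem \ref{thm:0.1}.}
Put $\mc K=\bigoplus_\xi\End(\mc V_{\xi,k^1}\oplus\mc V_{\xi,0})^{W_\xi}$. By Theorem \ref{thm:5.2} and Lemma \ref{lem:1.2}.b we have unitriangular maps
\begin{equation}\label{eq:6.1}
\mc H(\mc R,q)\to\mc J_{k^1}\to\mc K\leftarrow\mc J_0\leftarrow\mc O(T)\rtimes W .
\end{equation}
For every $k\in\mf k_\C$, formula \eqref{eq:5.1} makes $\mc K$ a finite type $\mc O(T)^W$-algebra. The left half of \eqref{eq:6.1} is linear for the structure at $k^1$, and the right half for the structure at 0. The maps $\gamma$ are rational, so for a suitable $N$ the functions \eqref{eq:5.1} are Laurent polynomials in the $q(s)^{1/N}$. Changing one coordinate of $\mf k$ at a time, we connect the two structures by finitely many algebraic variations.

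The group $\Gamma$ acts on $T$, and $D=\Hom(X/\Z R,\C^\times)$ acts on $T$ by translations. Both act on $\mc H$ and permute the data $\xi$. The induced isomorphisms between the $\mc V_\xi$ are canonical up to $\C^\times$. Hence $D\rtimes\Gamma$ acts on \eqref{eq:6.1}, preserving the levels and compatibly with all the $\mc O(T)^W$-structures.

Let $B$ be one of the five algebras. The action of $D$ grades $B$ by $X/\Z R$, so $B\rtimes\Gamma$ is graded by $\mf A$. Writing $\bar\omega$ for the image of $\omega\in\Omega$ in $\mf A$, we define
\[
B^\sharp=\bigoplus\nolimits_{\omega\in\Omega}\omega\otimes(B\rtimes\Gamma)_{\bar\omega}\ \subset\ \C[\Omega,\mu]\otimes(B\rtimes\Gamma).
\]
The elements of length zero give a homomorphism from $\mf A$ to the units of $B\rtimes\Gamma$, with one unit in every degree. For $B=\mc K$ we let them act on both summands. Therefore $B^\sharp=B^D\rtimes\C[\Omega,\mu]$. By Lemma \ref{lem:A.1}, applying $\sharp$ to \eqref{eq:6.1} gives again unitriangular maps. The outer terms become the two algebras in the theorem.

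It remains to consider the centre $Z$ of $\C[W^\af\rtimes\Omega,\mu]$. Its elements commute with $\Z R$ and with $W$. So they have the form $\sum_\omega\omega\otimes f_\omega$, where $\bar\omega\in X/\Z R$ and $f_\omega\in\mc O(T)^W$ has degree $\bar\omega$. The only further condition is invariance under $\Omega$, and this does not involve $q$. By the Bernstein presentation, the same expressions form the centre of $\mc H(\mc R,q)^\sharp$. They also turn every $B^\sharp$ into a finite type $Z$-algebra, and the above variations into algebraic variations of the $Z$-structure. Lemma \ref{lem:1.1} finishes the proof. $\qquad\Box$
\\[2mm]
\emph{Proof of Corollary \ref{cor:0.2}.}
In the tame case every Bernstein block has a type \cite{Fin}. Its Hecke algebra has the form $\mc H(W^\af,q)\rtimes\C[\Omega,\mu]$, with $q>1$ and with $\Omega$ containing a lattice of finite index \cite{AFMO}. For depth zero blocks this presentation is due to Morris \cite{Mor}. The algebra is finite over its centre, so the commutator of $\mu$ on that lattice has finite order. Hence $\mu$ is trivial on a sublattice of finite index, and Theorem \ref{thm:0.1} applies. $\qquad\Box$
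\\[2mm]
The same argument covers the symplectic and special orthogonal groups in any residual characteristic, by \cite{Hei}.

\appendix
\section{Appendix: Clifford theory}

\begin{lem}\label{lem:A.1}
Let $\phi:A\to B$ be a unitriangular morphism between unital algebras.
\begin{description}
\item[a)] Let $(\Omega,\mu)$ be as in the introduction. Suppose that a finite quotient of $\Omega$ acts on $A$ and $B$, commuting with $\phi$ and preserving levels. Then $A\rtimes\C[\Omega,\mu]\to B\rtimes\C[\Omega,\mu]$ is unitriangular.
\item[b)] Let a finite abelian group $D$ act in the same way. Suppose that for every character of $D$, the corresponding eigenspaces in $A$ and in $B$ contain units. Then $A^D\to B^D$ is unitriangular.
\end{description}
\end{lem}
\emph{Proof.}
a) Let $\Omega_0$ be the kernel of the action. Tensoring with $\C[\Omega_0,\mu]$ preserves unitriangularity. After that we are left with a twisted crossed product by the finite group $\Gamma=\Omega/\Omega_0$, to which Clifford theory applies as in \cite[Appendix]{Sol1}.

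Let $M\in\Irr(B)$ have level $c$, and let $A_c$ be the ideal from the proof of Lemma \ref{lem:1.1}. Then $M^\circ$ is the quotient of $A_cM$ by its largest submodule annihilated by a power of $A_c$. Since $A_c$ is $\Gamma$-stable, the bijection $M\mapsto M^\circ$ is equivariant. Moreover the intertwiners of $M$ for its stabilizer $\Gamma_M$ induce intertwiners of $M^\circ$, with the same cocycle. The irreducible modules of the two crossed products are therefore $\Ind(M\otimes\sigma)$ and $\Ind(M^\circ\otimes\sigma)$, for the same projective representations $\sigma$ of $\Gamma_M$. The second occurs once in the first. The other composition factors lie over $A$-modules of larger level.

b) Let $p\in\C[D]$ be the averaging idempotent. The condition on units says that $p$ is full in $A\rtimes D$ and in $B\rtimes D$. So $N\mapsto pN$ is a Morita equivalence with $A^D$, respectively $B^D$. It commutes with restriction along $\phi$, and b) follows from a). $\qquad\Box$

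\end{document}
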